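\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Qn}{\mathcal Q^{\rm near}}
\newcommand{\Qm}{\mathcal Q^{\rm mid}}
\newcommand{\Qf}{\mathcal Q^{\rm far}}
\newcommand{\um}{\underline m}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\title[Failure of the scaling hypothesis]{Failure of the scaling hypothesis for Smoluchowski's coagulation equation via phase synchronization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the scaling hypothesis for Smoluchowski's coagulation equation, which predicts that rapidly decaying solutions become self-similar when the kernel is homogeneous of degree $\gamma<1$. The hypothesis has been proved for the constant kernel and its small perturbations, while the known oscillatory examples use kernels that forbid most collisions. We show that it fails for strictly positive kernels. For every $\gamma<1$, we construct an open set of homogeneous kernels comparable to $(x+y)^\gamma$, including real-analytic ones, for which the solution issued from monomers has no scaling limit under any normalization. To this end, we regard the binary logarithm of the cluster size as the phase of an oscillator, disintegrate the solution along dyadic cells, and derive a Gr\"onwall inequality for the dispersion of the phases. This gives a convex invariant set for a Poincar\'e map. A fixed point of this map is a mass-conserving solution which is periodic and nonconstant in self-similar variables.
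\end{abstract}

\maketitle

\section{Introduction}\label{sec:1}
The growth of clusters by binary merging occurs in aerosols, colloids, polymer solutions and planetary disks. Its basic mean-field description is Smoluchowski's coagulation equation \cite{Sm}, for which we refer to \cite{Al,B-L-L,Le}. Let $f_t(dx)$ be the concentration of clusters of size $x>0$, and let $K(x,y)$ be the rate at which clusters of sizes $x$ and $y$ merge. In weak form, the Cauchy problem reads
\begin{equation}\label{A-1}
\begin{cases}
\displaystyle \frac{d}{dt}\langle f_t,\varphi\rangle=\frac12\iint K(x,y)\,\Delta\varphi(x,y)\,f_t(dx)f_t(dy),\quad t>1,\\[2mm]
\displaystyle f_1=f^{\rm in},
\end{cases}
\end{equation}
where $\langle f,\varphi\rangle:=\int\varphi\,df$ and $\Delta\varphi(x,y):=\varphi(x+y)-\varphi(x)-\varphi(y)$. The equation is autonomous, and we start it at $t=1$ for convenience. For $f^{\rm in}=\delta_1$, it is the discrete coagulation equation issued from monomers.

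We consider kernels which are homogeneous of degree $\gamma<1$, and we set $\alpha:=1-\gamma$. For $\ell>0$, define the mass-preserving dilation
\[
\langle S_\ell f,\varphi\rangle:=\ell\int\varphi(x/\ell)\,f(dx).
\]
If $f_t$ solves the equation, then so does $S_\ell f_{\ell^\alpha t}$. The \emph{scaling hypothesis} goes back to Friedlander and Wang \cite{F-W} and was developed for general homogeneous kernels by van Dongen and Ernst \cite{D-E}. It asserts that solutions with rapidly decaying data become invariant under this symmetry. In a weak form, it says that there are a typical size $\ell(t)>0$ and a nonzero Radon measure $F$ on $(0,\infty)$ such that
\begin{equation}\label{A-2}
\lim_{t\to\infty}\langle S_{\ell(t)}f_t,\varphi\rangle=\langle F,\varphi\rangle,\quad\forall~\varphi\in C_c(0,\infty).
\end{equation}
Its validity is a long-standing open problem in coagulation theory. Some nondegeneracy of $K$ is certainly needed. If $K(1,2^j)=0$ for all $j\ge1$, then monomers produce only the sizes $2^k$, and the rescaled solution keeps oscillating. This obstruction disappears when $K>0$, since every integer size is then created at once.

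We work in the following class of solutions. Set $q:=2\min\{\gamma,0\}$ and $M_p(f):=\langle f,x^p\rangle$. Let $\mathcal M$ be the set of nonnegative Borel measures on $(0,\infty)$ with $M_1(f)=1$ and $M_p(f)<\infty$ for all $p\ge q$. For $f\in\mathcal M$, the probability measure $g:=xf$ is called the mass distribution.

\begin{definition}\label{D1.1}
\emph{(Measure-valued solutions)}
A family $(f_t)\subset\mathcal M$ is a solution to \eqref{A-1} if the following conditions hold.
\begin{enumerate}
\item For each $p\ge q$, the moment $M_p(f_t)$ is locally bounded in $t$.
\item For each $\varphi\in C^1_c(0,\infty)$, equation \eqref{A-1} holds in time-integrated form.
\end{enumerate}
\end{definition}

The question treated in this paper is the following:
\begin{quote}
``Does \eqref{A-2} hold for compactly supported data whenever the homogeneous kernel is smooth and lies between two positive multiples of $(x+y)^\gamma$?''
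\end{quote}
We show that the answer is negative for every $\gamma<1$, already for monomer data. For the same kernels, we construct a solution which is invariant under a discrete group of scalings but is not self-similar (see Theorem \ref{main}). To our knowledge, these are the first counterexamples with a strictly positive homogeneous kernel and rapidly decaying data.

Our strategy is taken from the work of Ha, Hwang, Thieullen and Yoon \cite{H-H-T-Y} on periodic solutions for mean-field coupled oscillators, which builds on \cite{O-K-T}. They disintegrate the solution into one-dimensional fibers and use its barycenter as a clock. Gr\"onwall inequalities then control the dispersion of the phases and the variation from one fiber to another, and Schauder's theorem is applied on a section of the resulting invariant set. We apply this scheme to the phase $\log_2x$ modulo one. When two clusters of nearly equal size merge, their phases are approximately averaged, so coagulation acts as a synchronizing coupling. The fibers are the dyadic cells of the size axis.

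Two new difficulties arise. First, a positive kernel creates clusters of every phase, so the dispersion must be measured in mean square. Its dissipation detects only the variance inside each cell. We recover the differences between cells through a correction term, in the spirit of hypocoercivity \cite{Vi}. Second, cells far below the typical size carry very little mass, so a small total dispersion does not prevent them from being disordered. We control them by letting very small clusters be absorbed by very large ones, whose phases hardly change in such a collision. Our invariant set is convex in the linear sense, and the geodesic convexity of \cite{H-H-T-Y} is not needed.

We proceed as follows. Section \ref{sec:2} contains earlier results, the assumptions on the kernel, basic a priori bounds and the main theorem. In Section \ref{sec:3}, we introduce the phase variables and the Poincar\'e map. In Section \ref{sec:4}, we prove the dispersion estimate and obtain an invariant set. The main theorem is proved in Section \ref{sec:5}. In Section \ref{sec:6}, we show that the periodic solution has full support, and Section \ref{sec:7} lists some questions that remain open.

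\section{Preliminaries}\label{sec:2}
In this section, we review what is known about \eqref{A-2}, describe our kernels, and collect the estimates which do not involve phases.

\subsection{Previous results}
For the constant kernel, \eqref{A-2} was proved in \cite{K-P,M-P1} by transform methods. Self-similar profiles for large classes of kernels were constructed in \cite{E-M-R,F-L}. Convergence to such a profile was obtained for small perturbations of the constant kernel by Ca\~nizo and Throm \cite{C-T} and by Throm \cite{Th}. Heavy-tailed data can have complicated scaling dynamics even for solvable kernels \cite{M-P2}, but that mechanism is absent for compactly supported data.

The works closest to ours concern kernels concentrated near the diagonal. For homogeneity one, Herrmann, Niethammer and Vel\'azquez \cite{H-N-V} gave formal and numerical evidence that such kernels produce peaks and oscillations. Lauren\c{c}ot, Niethammer and Vel\'azquez \cite{L-N-V} proved oscillatory behavior for the diagonal kernel, for which only equal sizes merge. Bonacini, Niethammer and Vel\'azquez \cite{B-N-V} proved concentration into stationary dyadic peaks for a coagulation--fragmentation equation whose coagulation kernel is supported near the diagonal. The picture of dyadic peaks, described by their masses, means and variances, comes from these papers. We also mention the stationary constant-flux solutions of \cite{F-L-N-V}, which oscillate in the size variable.

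We use the following part of Norris' well-posedness theorem \cite[Theorem 2.1]{No}. Let $w(x)\ge x$ be continuous, with $w(\ell x)\le\ell w(x)$ for $\ell\ge1$. Suppose that
\[
K(x,y)\le\min\{w(x)w(y),\,w(x)+w(y)\},\qquad\langle f^{\rm in},w+w^2\rangle<\infty.
\]
Then \eqref{A-1} has a unique global solution. It conserves mass, and $\langle f_t,w^2\rangle$ is locally integrable in time.

For $0\le K\le(x+y)^\gamma$ and $f^{\rm in}\in\mathcal M$, this applies with $w=1+x+x^{q/2}$. The moments of order $q\le p\le1$ are nonincreasing. For $p>1$, the truncation $\varphi_N=x\min\{x,N\}^{p-1}$ satisfies $K\Delta\varphi_N\le C_p\,y^\gamma\varphi_N(x)$ for $y\le x$, so $M_p$ is locally bounded by Gr\"onwall's inequality. Thus there is a unique solution in the sense of Definition \ref{D1.1}. The moment bounds also show that $t\mapsto f_t$ is $C^1$ in total variation with any weight $x^q+x^p$, $p\ge1$. Hence \eqref{A-1} holds for all Borel functions dominated by such a weight.

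\subsection{A sufficient framework $(\mathcal A)$}
Let $R\ge2$, and let
\[
\rho=\rho(x,y):=\max\{x/y,\,y/x\}.
\]
We denote by $\mathcal K(\gamma,R)$ the class of kernels
\[
K(x,y)=(x+y)^\gamma\,\chi(\rho(x,y))
\]
satisfying the following conditions.
\begin{itemize}
\item $(\mathcal A_1)$ (Boundedness): $\chi:[1,\infty)\to[0,1]$ is continuous.
\item $(\mathcal A_2)$ (Merging of comparable sizes): $\chi\ge1/2$ on $[1,10/7]$.
\item $(\mathcal A_3)$ (Weak intermediate interaction): $\chi\le e^{-R}$ on $[13/9,R]$.
\item $(\mathcal A_4)$ (Absorption of small clusters): $\chi\ge1/2$ on $[2R,\infty)$.
\end{itemize}

\begin{remark}
The numerical values are chosen so that $\sqrt2<10/7<13/9<3/2$. The first inequality lets every cluster interact with the nearest point of a dyadic lattice. The last one ensures that a collision of ratio at most $13/9$ with a lattice cluster does not increase the dispersion.
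\end{remark}

\subsection{Examples in $\mathcal K(\gamma,R)$}\label{sec:2.3}
The variable $z=xy/(x+y)^2=\rho/(1+\rho)^2$ maps $\rho\in[1,\infty]$ homeomorphically onto $[0,1/4]$. Choose a continuous function $p_0:[0,1/4]\to[e^{-R}/2,3/4]$ which equals $3/4$ on the ranges in $(\mathcal A_2)$ and $(\mathcal A_4)$, and $e^{-R}/2$ on the range in $(\mathcal A_3)$. For every continuous $p$ with $\|p-p_0\|_\infty<e^{-R}/4$, the kernel
\[
K(x,y)=(x+y)^\gamma\,p\Big(\frac{xy}{(x+y)^2}\Big)
\]
belongs to $\mathcal K(\gamma,R)$ and satisfies
\[
\tfrac14e^{-R}(x+y)^\gamma\le K(x,y)\le(x+y)^\gamma.
\]
These $p$ form an open set in the uniform norm, and this set contains polynomials by the Weierstrass theorem. In particular, for $\gamma=0$ we obtain rational kernels lying between two positive constants.

\subsection{Collection of parameters and constants}
We use the following conventions.
\begin{enumerate}
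\item The small parameters are
\[
h:=R^{-\alpha},\qquad\sigma:=(h+R^{-1})^{1/2},\qquad\delta:=h\sigma^{3/2},\qquad\varepsilon:=e^{-R/2}.
\]
\item The letters $c,C$ denote positive constants depending only on $\gamma$ and on a fixed cutoff function. We write $X\asymp Y$ if $cY\le X\le CY$.
\item In Section \ref{sec:4}, we fix constants $k_+,L,n,\eta_1,\eta_2$, in this order, in terms of $\gamma$. The constants $c,C$ do not depend on these choices, whereas $c_*,C_*$ may depend on the choices already made. None of them depends on $R$ or $\chi$.
\item The parameter $R$ is chosen last. It is always assumed large in terms of all these constants.
\item A dot denotes the derivative $t\,d/dt$. We set
\[
a(x):=x^\alpha/t,\qquad b_k:=2^{\alpha k}\quad(k\in\mathbb Z).
\]
\end{enumerate}

\subsection{Preparatory lemmas}
From now on, $K\in\mathcal K(\gamma,R)$. We first show that the mass stays at sizes of order $t^{1/\alpha}$.

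\begin{lemma}\label{L2.1}
There are constants $A_j\ge2^\alpha$, $j\ge0$, depending only on $\gamma$ and $j$, with the following property. If a solution satisfies
\begin{equation}\label{B}
g_t((0,x])\le A_0\,a(x)\quad(x>0),\qquad\int a^j\,dg_t\le A_j^j\quad(j=1,2,\dots)
\end{equation}
at $t=1$, then it satisfies \eqref{B} for all $t\ge1$.
\end{lemma}

\begin{proof}
\noindent$\bullet$ Step A (Large sizes): Let $p=1+j\alpha$. For $y\le x$,
\[
(x+y)^p-x^p-y^p\le py(x+y)^{p-1}\le2p\,xy(x+y)^{p-2}.
\]
Since $p-2+\gamma=(j-1)\alpha$, Jensen's inequality gives
\[
\frac{dM_p}{dt}\le p\iint(x+y)^{(j-1)\alpha}g_t(dx)g_t(dy)\le C_jM_p^{1-1/j}.
\]
Thus $M_p^{1/j}\le A_jt$ is preserved if $A_j\ge C_j$.

\medskip
\noindent$\bullet$ Step B (Small sizes): Set $G(t,x):=g_t((0,x])$. The function $y\mapsto y\mathbf 1_{\{y\le x\}}$ is subadditive, so every collision gives a nonpositive contribution to $\partial_tG$. We keep only the pairs in $(3x/4,x]^2$ and use $(\mathcal A_2)$ to find
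\[
\partial_tG(t,x)\le-c_0x^{-\alpha}\big(G(t,x)-G(t,3x/4)\big)^2,
\]
with $c_0=c_0(\gamma)>0$. Let $\vartheta:=(1+(3/4)^\alpha)/2<1$, and take $A_0\ge c_0^{-1}(1-\vartheta)^{-2}$.

Suppose that $G\le Bx^\alpha/t$ on $[1,t_*]\times(0,\infty)$, where $\vartheta B\ge A_0$. At any point where $G\ge\vartheta Bx^\alpha/t$, we have
\[
\partial_tG\le-c_0(1-\vartheta)^2B^2x^\alpha/t^2\le\partial_t(\vartheta Bx^\alpha/t).
\]
Since $G(1,x)\le\vartheta Bx^\alpha$, the bound holds with $\vartheta B$ in place of $B$. As $G$ is nonincreasing in time, we may start from any $B=A_0\vartheta^{-i}\ge A_0t_*$. After $i$ iterations we reach $B=A_0$.
\end{proof}

Next, we write
\[
\frac t2\iint K\Delta\varphi\,df_t\,df_t=\Qn[\varphi]+\Qm[\varphi]+\Qf[\varphi],
\]
where the three terms correspond to $\rho\le13/9$, $13/9<\rho<R$ and $\rho\ge R$. The last term describes the loss of the small partner and the growth of the large one:
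\[
\Qf[\varphi]=-\langle f_t,\kappa\varphi\rangle+\mathcal G[\varphi],
\]
where
\begin{align*}
\kappa(x)&:=t\int_{y\ge Rx}K(x,y)f_t(dy),\\
\mathcal G[\varphi]&:=t\iint_{y\le x/R}K(x,y)\big(\varphi(x+y)-\varphi(x)\big)f_t(dx)f_t(dy).
\end{align*}

\begin{lemma}\label{L2.2}
Suppose that \eqref{B} holds. Then we have the following estimates.
\begin{enumerate}
\item The rate of near collisions satisfies
\[
t\int_{\rho\le13/9}K(x,y)f_t(dy)\le\frac{C}{a(x)}\,g_t\Big(\Big[\frac{9x}{13},\frac{13x}9\Big]\Big)\le C\min\Big\{1,\frac1{a(x)}\Big\}.
\]
\item If $|\varphi|\le x(1+a)$, then $|\Qm[\varphi]|\le C\varepsilon$.
\item The absorption rate satisfies $\kappa(x)\le Ch/a(x)$.
\item If $|\varphi(x+y)-\varphi(x)|\le y\,w(x)$ for $0<y\le x/R$, then
\[
|\mathcal G[\varphi]|\le Ch\int w\,dg_t.
\]
In particular, $\langle f_t,\kappa x\rangle=\mathcal G[x]\le Ch$.
\end{enumerate}
\end{lemma}

\begin{proof}
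For (1), we use $K(x,y)/y\le Cx^{-\alpha}$ on the region of integration, together with \eqref{B} and $M_1=1$. The same computation with $(\mathcal A_3)$ bounds the rate of intermediate collisions by $CR^Ce^{-R}\le C\varepsilon$. Since
\[
|\Delta\varphi|\le Cx(1+a(x))+Cy(1+a(y)),
\]
this proves (2). For $y\ge Rx$, we have $K(x,y)/y\le C(Rx)^{-\alpha}$, which gives (3). Finally, (4) follows from
\[
t\int_{y\le x/R}K(x,y)\,y\,f_t(dy)\le Ctx^\gamma g_t((0,x/R])\le Chx.\qedhere
\]
\end{proof}

\subsection{Description of main results}
We measure the coherence of the phases by the Kuramoto order parameter of the mass distribution:
\[
Z(f):=\int e^{2\pi\mathrm i\log_2x}\,g(dx).
\]
Note that $|Z(f)|=1$ exactly when $f$ is carried by a geometric sequence of ratio two.

\begin{theorem}[Main result]\label{main}
For every $\gamma<1$, there exist $R_0$ and $C$ such that the following assertions hold for all $R\ge R_0$ and $K\in\mathcal K(\gamma,R)$.
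\begin{enumerate}
\item Let $f^{\rm in}\in\mathcal M$ be supported in $[1,1+e^{-R}]$. Then the solution to \eqref{A-1} satisfies
\begin{equation}\label{sync}
|Z(f_t)|\ge1-CR^{-\alpha},\qquad t\,\Big|\frac d{dt}Z(f_t)\Big|\le CR^{-\alpha},\qquad\forall~t\ge1.
\end{equation}
Moreover, \eqref{A-2} fails for every function $\ell(t)>0$ and every $F\ne0$.
\item There exist $\lambda$ with $|\lambda-2|\le CR^{-\alpha}$ and a solution $(f^*_t)_{t>0}\subset\mathcal M$ such that
\begin{equation}\label{per}
S_\lambda f^*_{\lambda^\alpha t}=f^*_t,\qquad\forall~t>0.
\end{equation}
This solution also satisfies \eqref{sync} and violates \eqref{A-2}. In particular, $S_{t^{1/\alpha}}f^*_t$ is a nonconstant periodic function of $\log t$.
\end{enumerate}
\end{theorem}

The first assertion covers both monomer data and smooth densities. By Subsection \ref{sec:2.3}, it also shows that the convergence result of \cite{C-T} for small bounded perturbations of the constant kernel does not extend to all kernels of degree zero lying between two positive constants.

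\section{Phase variables and the Poincar\'e map}\label{sec:3}
In this section, we define the dispersion around a dyadic lattice and show that the best lattice moves slowly. This allows us to define a return map.

\subsection{Disintegration along dyadic cells}
For a phase $\theta\in\mathbb R$ and $k\in\mathbb Z$, we set
\[
\lambda_k:=2^{k+\theta},\qquad I_k:=[\lambda_k/\sqrt2,\sqrt2\lambda_k),\qquad\xi(x):=\frac x{\lambda_k}-1\quad(x\in I_k).
\]
The \emph{core} of the cell $I_k$ is its subset $\{|\xi|\le1/100\}$. We denote by $\mu_k$ the image of $\lambda_kf|_{I_k}$ under $\xi$, so that $\mu_k(\mathbb R)\asymp g(I_k)$.

With $d(x):=\dist(\log_2x-\theta,\mathbb Z)$, define
\[
\Psi(x)=\Psi_\theta(x):=\min_{k\in\mathbb Z}\frac{(x-\lambda_k)^2}{\lambda_k}=4x\sinh^2\Big(\frac{\log2}2\,d(x)\Big)\asymp x\,d(x)^2.
\]
On $I_k$ we have $\Psi=\lambda_k\xi^2$. The dispersion functionals are
\[
D_k:=\int\xi^2d\mu_k,\qquad D:=\langle f,\Psi\rangle=\sum_kD_k,\qquad H:=\langle f,a\Psi\rangle.
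\]
We write $D[\theta]$ and $H[\theta]$ when the phase has to be specified. The relation with the order parameter is
\begin{equation}\label{C-1}
1-\operatorname{Re}\big(e^{-2\pi\mathrm i\theta}Z\big)=\int(1-\cos2\pi d)\,dg\asymp D[\theta].
\end{equation}
Since $d$ is bounded and Lipschitz in $\log_2x-\theta$, we have, for $i=0,1$ and $0<y\le x/R$,
\begin{align}
|(a^i\Psi)(x+y)-(a^i\Psi)(x)|&\le Cy\,a(x)^i\big(d(x)+R^{-1}\big),\label{C-2}\\
|\Psi_{\tilde\theta}(x)-\Psi_\theta(x)|&\le Cx\,|\tilde\theta-\theta|\big(d(x)+|\tilde\theta-\theta|\big).\label{C-3}
\end{align}
The next lemma contains the synchronization mechanism.

\begin{lemma}\label{L3.1}
Suppose that $\rho(x,y)\le13/9$, so that $x$ and $y$ lie in the same cell or in adjacent cells.
\begin{enumerate}
\item If $x,y\in I_k$, then $x+y\in I_{k+1}$ and
\[
\xi(x+y)=\frac{\xi(x)+\xi(y)}2,\qquad\Delta\Psi(x,y)=-\frac{\lambda_k}2\big(\xi(x)-\xi(y)\big)^2.
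\]
\item If $x$ and $y$ lie in different cells and one of them lies in a core, then $\Delta\Psi(x,y)\le0$.
\item In all cases, $\Psi(x+y)+(x-y)^2/x\le C(\Psi(x)+\Psi(y))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assertion (1) is a direct computation. For (2), we may assume by scaling that $\theta=0$ and $y\in[0.99,1.01]$. If $x\ge\sqrt2$, then $x\le1.459$, and
\[
2\Psi(x+y)\le(x+y-2)^2\le0.47^2<0.54^2\le(2-x)^2=2\Psi(x).
\]
If $x<1/\sqrt2$, then $x\ge0.685$, and
\[
2\Psi(x+y)\le(2-x-y)^2\le0.33^2<0.37^2\le(2x-1)^2=2\Psi(x).
\]
For points of the same cell, (3) follows from (1). Points of different cores have ratio at least $1.98/1.01>13/9$. Hence, for points of different cells, $\Psi(x)+\Psi(y)\ge cx$, whereas the left-hand side in (3) is at most $Cx$.
\end{proof}

We also note that $\sqrt2/0.99<10/7$. Therefore $(\mathcal A_2)$ gives
\begin{equation}\label{C-4}
\rho(x,y)\le\frac{10}7\quad\mbox{and}\quad K(x,y)\ge c\lambda_k^\gamma\qquad\mbox{for $x\in I_k$ and $y$ in the core of $I_k$}.
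\end{equation}

\subsection{A rough estimate}
We begin with bounds relative to a lattice at rest.

\begin{lemma}\label{L3.2}
Let $f_t$ be a solution satisfying \eqref{B} and vanishing on $(0,x_0)$ for some $x_0\ge0$. For a fixed phase $\theta$, set $Y:=D[\theta]+H[\theta]$. Then
\[
\dot Y\le C_1Y+Ch\sigma^2\int_{x\ge Rx_0}(1+a)\,dg_t+C\varepsilon,\qquad|\dot Z|\le C(D[\theta]+h),
\]
where $C_1\ge1$ depends only on $\gamma$.
\end{lemma}

\begin{proof}
Let $\varphi=(1+a)\Psi$. The terms coming from $\dot a=-a$ and from $\kappa$ are nonpositive. Lemmas \ref{L3.1}(3) and \ref{L2.2} give $\Qn[\varphi]\le CY$ and $|\Qm[\varphi]|\le C\varepsilon$. Only sizes $x\ge Rx_0$ contribute to $\mathcal G$, so \eqref{C-2} and Young's inequality yield
\[
|\mathcal G[\varphi]|\le Ch\int_{x\ge Rx_0}(1+a)(d+R^{-1})\,dg_t\le Y+Ch\sigma^2\int_{x\ge Rx_0}(1+a)\,dg_t.
\]
This proves the first estimate.

For the second, let $\varphi(x)=xe^{2\pi\mathrm i\log_2x}$. Then $\varphi(2x)=2\varphi(x)$, $|\varphi'|\le C$ and $|\varphi''|\le C/x$. For $\rho\le13/9$, it follows that
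\[
|\Delta\varphi|=\Big|2\varphi\Big(\frac{x+y}2\Big)-\varphi(x)-\varphi(y)\Big|\le C\frac{(x-y)^2}x\le C(\Psi(x)+\Psi(y)).
\]
Thus $|\Qn[\varphi]|\le CD[\theta]$. The other terms are at most $Ch$ by Lemma \ref{L2.2}.
\end{proof}

\subsection{The Poincar\'e map}
Whenever $Z(f_t)\ne0$, we write $Z(f_t)=|Z(f_t)|e^{2\pi\mathrm i\theta(t)}$ with $\theta$ continuous. Unless a phase is specified, cells and functionals along a solution now refer to this mean phase $\theta(t)$. As a clock, we use the position of the typical size relative to the lattice:
\[
s(t):=\alpha^{-1}\log_2t-\theta(t).
\]
The section is
\[
\Sigma:=\big\{f\in\mathcal M:\ \eqref{B}\mbox{ holds},\quad\operatorname{Im}Z(f)=0,\quad D[0]+H[0]\le h\sigma\big\},
\]
where all quantities are evaluated at $t=1$. By \eqref{C-1}, we have $Z\ge3/4$ on $\Sigma$, and we take $\theta(1)=s(1)=0$.

\begin{lemma}\label{L3.3}
Let $f^{\rm in}\in\Sigma$. For $1\le t\le4^\alpha$, the mean phase is well defined and
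\begin{equation}\label{C-5}
|\dot Z|+|\dot\theta|\le Ch,\qquad D+H\le Ch\sigma,\qquad\dot s\asymp1.
\end{equation}
There is a unique $T\in(1,4^\alpha)$ with $s(T)=1$, and $|T^{1/\alpha}-2|\le Ch$.
\end{lemma}

\begin{proof}
Lemma \ref{L3.2} with $x_0=0$ gives $D[0]+H[0]\le Ch\sigma$ and then $|\dot Z|\le Ch$. Hence $|Z|\ge1/2$ and $|\theta|+|\dot\theta|\le Ch$. By \eqref{C-3} and \eqref{B},
\[
D+H\le C(D[0]+H[0]+\theta^2)\le Ch\sigma.
\]
The remaining claims follow from $\dot s=(\alpha\log2)^{-1}-\dot\theta$ and $T^{1/\alpha}=2^{1+\theta(T)}$.
\end{proof}

We define the Poincar\'e map on $\Sigma$ by
\[
Pf^{\rm in}:=S_{T^{1/\alpha}}f_T.
\]
The measure $Pf^{\rm in}$ satisfies \eqref{B} at time one, and $Z(Pf^{\rm in})=|Z(f_T)|>0$. Since $T^{1/\alpha}=\lambda_1(T)$, its fiber $\mu_k$ is the fiber $\mu_{k+1}$ of $f_T$. Its functionals $D$ and $H$ are those of $f_T$ at time $T$.

For $1\le t\le T$, we have $a\asymp b_k$ on $I_k$. Thus \eqref{B} implies
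\begin{equation}\label{C-6}
\sum_{j\le k}\mu_j(\mathbb R)\le Cb_k,\qquad\sum_{j\ge k}\mu_j(\mathbb R)\le\frac C{b_k},\qquad\sum_{|j|\le k_0}\mu_j(\mathbb R)\ge\frac12,
\end{equation}
for a positive integer $k_0$ depending only on $\gamma$.

\section{Dispersion estimate of the phases}\label{sec:4}
In this section, we construct a subset of $\Sigma$ which is invariant under $P$. Let $k_+>k_0$ and $n\ge1$ be integers to be chosen, and set
\[
k_-:=-\lceil\log_2R\rceil-n,\qquad\mbox{so that}\qquad c_*h\le b_{k_-}\le h.
\]
We treat three ranges of cells differently. Below $k_-$, the dispersion is removed by absorption. Between $k_-$ and $k_+$, it is removed by averaging. Above $k_+$, it is controlled by the decay of the weight $a$ in $H$.

\subsection{Occupation of the cores}
Averaging is effective only if each core carries enough mass. Fix a smooth even function $\zeta:\mathbb R\to[0,1]$ which is nonincreasing on $[0,\infty)$, equals one on $[0,1/200]$ and vanishes on $[1/100,\infty)$. Then
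\begin{equation}\label{D-1}
\zeta\Big(\frac{\xi+\xi_*}2\Big)\ge\zeta(\xi)\zeta(\xi_*).
\end{equation}
For a constant $L\ge1$, we define the core masses and their barriers by
\[
m_k:=\int\zeta\,d\mu_k,\qquad\um_k:=\frac h{e^{Lh/b_k}-1}.
\]
Note that
\begin{equation}\label{D-2}
\frac{b_k}L\,e^{-Lh/b_k}\le\um_k\le\frac{b_k}L.
\end{equation}
In particular, $\um_{k-1}\ge c_*b_k$ for $k\ge k_-$.

\begin{lemma}\label{L4.1}
There is $L$, depending only on $\gamma$ and $k_+$, such that the following assertions hold for every $f^{\rm in}\in\Sigma$.
\begin{enumerate}
\item $m_{k_+}(Pf^{\rm in})\ge\um_{k_+}$.
\item If $k_-\le k\le k_+$ and $m_k(f^{\rm in})\ge\um_k$, then $m_k(t)\ge\um_{k-1}$ on $[1,T]$. In particular, $m_{k-1}(Pf^{\rm in})\ge\um_{k-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
\noindent$\bullet$ Step A (Differential inequality): We claim that, for $k\ge k_-$ and $t\in[1,T]$,
\begin{equation}\label{D-3}
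\dot m_k\ge\frac{c\,m_{k-1}^2-Cm_k(m_k+h)}{b_k}-Chb_k.
\end{equation}
We use the test function $\varphi(x)=\lambda_k\zeta(x/\lambda_k-1)$. By \eqref{C-4} and \eqref{D-1}, pairs in the core of $I_{k-1}$ give a gain of at least $cm_{k-1}^2/b_k$.

A near partner of a point in the core of $I_k$ lies in $[0.68\lambda_k,1.46\lambda_k]$. This interval meets no other core, so its mass is at most $C(m_k+D)\le C(m_k+h)$. By Lemma \ref{L2.2}(1) and (3), the loss due to near collisions and to $\kappa$ is at most $Cm_k(m_k+h)/b_k$.

The term $\mathcal G[\varphi]$ and the motion of the lattice contribute at most $Ch\,g_t(I_k)\le Chb_k$ in absolute value. Finally, $|\Qm[\varphi]|\le C\varepsilon\le Chb_k$ for large $R$. This proves \eqref{D-3}.

\medskip
\noindent$\bullet$ Step B (Proof of (1)): The set $\{|\xi|>1/200\}$ has mass at most $CD$. Hence \eqref{C-6} gives an index $|j|\le k_0$ with $m_j(1)\ge c$. Since $m_k\le2$, inequality \eqref{D-3} yields
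\[
\dot m_k\ge c'm_{k-1}^2-C'm_k-C'h,\qquad j\le k\le k_++1,
\]
where $c',C'$ depend only on $\gamma$ and $k_+$. For small $h$, the mass $m_j$ is therefore bounded below on $[1,T]$.

Divide the range $[0,\log T]$ of $\log t$ into $k_++1-j$ equal intervals, and recall that $\log T\asymp1$. By induction, $m_{j+i}$ is bounded below from the end of the $i$-th interval on. Thus $m_{k_++1}(T)\ge c''$, with $c''>0$ depending only on $\gamma$ and $k_+$. By \eqref{D-2}, assertion (1) holds if $L\ge b_{k_+}/c''$.

\medskip
\noindent$\bullet$ Step C (Proof of (2)): As long as $m_k\ge\sqrt h\,b_k$, the last term in \eqref{D-3} is at most $Cm_k^2/b_k$ in absolute value, and so
\[
t\frac d{dt}\log\Big(1+\frac h{m_k}\Big)=-\frac{h\,\dot m_k}{m_k(m_k+h)}\le\frac{Ch}{b_k}.
\]
If $(2^\alpha-1)L$ exceeds a constant depending only on $\gamma$, integration gives
\[
\log\Big(1+\frac h{m_k(t)}\Big)\le\frac{(L+C)h}{b_k}\le\frac{Lh}{b_{k-1}}.
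\]
This means that $m_k(t)\ge\um_{k-1}$. Since $\um_{k-1}\ge c_*b_k>\sqrt h\,b_k$ for large $R$, the estimate continues up to time $T$.
\end{proof}

For the rest of this section, we assume that
\begin{equation}\label{D-4}
f^{\rm in}\in\Sigma,\qquad m_k(f^{\rm in})\ge\um_k\quad\mbox{for }k_-\le k\le k_+.
\end{equation}

\begin{lemma}\label{L4.2}
Under \eqref{D-4}, we have on $[1,T]$
\[
m_k\ge c_*b_k\quad(k_-\le k\le k_+),\qquad\kappa(x)\ge\frac{cn}L\quad(x\in I_k,\ k<k_-).
\]
\end{lemma}

\begin{proof}
The first bound follows from Lemma \ref{L4.1}(2). Let $x\in I_k$ with $k<k_-$, and let $-n<j\le0$. Every $y$ in the core of $I_j$ satisfies $y/x\ge0.99\cdot4R/\sqrt2>2R$. By $(\mathcal A_4)$, this core contributes at least $cm_j/b_j$ to $\kappa(x)$. For large $R$, we have $Lh/b_{j-1}\le1$, and \eqref{D-2} gives $m_j\ge\um_{j-1}\ge cb_j/L$. We sum over the $n$ values of $j$.
\end{proof}

\subsection{Dissipation within and between cells}
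For $k_-\le k\le k_+$, we introduce the mean of the core and two variances:
\[
u_k:=\frac1{m_k}\int\xi\zeta\,d\mu_k,\qquad V_k:=\int(\xi-u_k)^2\zeta\,d\mu_k,\qquad W_k:=\int(\xi-u_k)^2d\mu_k.
\]
They satisfy
\begin{equation}\label{D-5}
0\le V_k=\min_{u\in\mathbb R}\int(\xi-u)^2\zeta\,d\mu_k\le\min\{W_k,D_k\}.
\end{equation}
We set
\begin{gather*}
W:=\sum_{k_-\le k\le k_+}W_k,\qquad\Gamma:=\sum_{k_-<k<k_+}b_k(u_k-u_{k-1})^2,\qquad D_-:=\sum_{k<k_-}D_k,\\
V:=(1-s)V_{k_-}+\sum_{k_-<k<k_+}V_k+sV_{k_+}.
\end{gather*}
The functional $\Gamma$ measures the variation from fiber to fiber, and it plays the role of the Lipschitz bound in \cite{H-H-T-Y}. The interpolation in $s$ makes the value of $V$ at time $T$ equal to its initial value for the datum $Pf^{\rm in}$.

\begin{lemma}\label{L4.3}
Suppose that \eqref{D-4} holds and that $n/L$ exceeds a constant depending only on $\gamma$. Then, almost everywhere on $[1,T]$,
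\begin{align}
\dot D&\le-c_*W-D_-+C_*\delta,\label{D-6}\\
\dot H&\le-H+CD+C\delta,\label{D-7}\\
\dot V&\ge c_*\Gamma-C_*W-C_*\delta.\label{D-8}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{C-3} and the time regularity of $f_t$, the functions $D$ and $H$ are Lipschitz. By \eqref{C-2}, \eqref{C-3}, \eqref{C-5} and Lemma \ref{L2.2}, the contributions of $\mathcal G$, $\Qm$ and $\dot\theta$ to $\dot D$ and $\dot H$ are bounded by
\[
Ch\int(1+a)(d+R^{-1})\,dg_t+C\varepsilon\le Ch\big(\sqrt{D+H}+R^{-1}\big)+C\varepsilon\le C\delta.
\]
In the last step we used $h\le\sigma^2$ and $R^{-1}\le\sigma^2$.

\medskip
\noindent$\bullet$ Case A (Estimate of $\dot D$): By Lemma \ref{L3.1}(1), pairs in a common cell give a nonpositive contribution to $\Qn[\Psi]$. For $k_-\le k\le k_+$, we keep the pairs whose second member lies in the core. By \eqref{C-4}, Jensen's inequality and Lemma \ref{L4.2}, they contribute at most
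\[
-\frac c{b_k}\iint(\xi-\xi_*)^2\zeta(\xi_*)\,\mu_k(d\xi)\mu_k(d\xi_*)\le-\frac{cm_k}{b_k}W_k\le-c_*W_k.
\]
By Lemma \ref{L3.1}(2), a pair in adjacent cells can give a positive contribution only if both members lie outside the cores. The part of $I_k$ outside its core has mass at most $CD_k$. Hence all such pairs contribute at most
\[
C\sum_k\frac{D_kD_{k+1}}{b_k}\le CD_-+C\frac{D^2}{b_{k_-}}\le CD_-+C_*h\sigma^2,
\]
where we used $D_{k+1}\le Cb_k$ for $k<k_-$. On the other hand, Lemma \ref{L4.2} gives
\[
-\langle f_t,\kappa\Psi\rangle\le-\frac{cn}LD_-.
\]
This proves \eqref{D-6} when $cn/L\ge C+1$.

\medskip
\noindent$\bullet$ Case B (Estimate of $\dot H$): The relation $\dot a=-a$ gives the term $-H$, and we discard all loss terms. For near collisions, Lemma \ref{L3.1}(3) gives
\[
(a\Psi)(x+y)\le C\big((a\Psi)(x)+(a\Psi)(y)\big).
\]
Their rate is at most $C/a$ by Lemma \ref{L2.2}(1). Thus $\Qn[a\Psi]\le CD$, and \eqref{D-7} follows.

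\medskip
\noindent$\bullet$ Case C (Estimate of $\dot V$): Since $m_k>0$, the functions $u_k$ and $V_k$ are $C^1$. By the minimality in \eqref{D-5}, we may keep $u_k$ frozen when differentiating $V_k$. The derivatives of the coefficients $1-s$ and $s$ contribute at most $CW$ in absolute value.

It remains to test the equation with the smooth nonnegative function
\[
\varphi(x)=\sum_{k_-\le k\le k_+}\omega_k\,\lambda_k\,\zeta\Big(\frac x{\lambda_k}-1\Big)\Big(\frac x{\lambda_k}-1-u_k\Big)^2,
\]
where $\omega_k\in[0,1]$ is the coefficient of $V_k$ in $V$. On its support, the sum of $\kappa$ and the rate of near collisions is at most $C+Ch/b_{k_-}\le C_*$. The corresponding loss is at most $C_*V\le C_*W$.

All gain terms in $\Qn[\varphi]$ are nonnegative. For $k_-<k<k_+$, we keep the pairs in the core of $I_{k-1}$. By \eqref{C-4}, \eqref{D-1} and Jensen's inequality, their gain is at least
\begin{align*}
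&\frac c{b_k}\iint\Big(\frac{\xi+\xi_*}2-u_k\Big)^2\zeta(\xi)\zeta(\xi_*)\,\mu_{k-1}(d\xi)\mu_{k-1}(d\xi_*)\\
&\hspace{2cm}\ge\frac{cm_{k-1}^2}{b_k}(u_{k-1}-u_k)^2\ge c_*b_k(u_k-u_{k-1})^2.
\end{align*}

Finally, we have $|\varphi|\le Cx$ and $|\varphi''|\le C/x$ everywhere, and $|\varphi'|+|\partial_\theta\varphi|/x\le C|\xi-u_k|$ on $I_k$ for $k_-\le k\le k_+$. By Taylor's formula and the Cauchy--Schwarz inequality, the contributions of $\mathcal G$, $\Qm$ and $\dot\theta$ are bounded by
\[
Ch(\sqrt W+R^{-1})+C\varepsilon\le W+C\delta.
\]
These estimates together give \eqref{D-8}.
\end{proof}

Next, we show that the dissipated quantities control the dispersion.

\begin{lemma}\label{L4.4}
Suppose that \eqref{D-4} holds and that $k_+$ exceeds a constant depending only on $\gamma$. Then, on $[1,T]$,
\[
D\le C_*(W+\Gamma+D_-)+\frac C{b_{k_+}}H.
\]
\end{lemma}

\begin{proof}
The mean phase minimizes the left-hand side of \eqref{C-1}. Hence $D\le CD[\tilde\theta]$ for every $\tilde\theta$. We choose $2^{\tilde\theta}=(1+u_0)2^\theta$. Since $|u_0|\le1/100$, we have $\Psi_{\tilde\theta}\le2\lambda_k(\xi-u_0)^2$ on $I_k$, and so
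\[
D\le C\sum_{k\in\mathbb Z}\int(\xi-u_0)^2d\mu_k.
\]
Let $X$ be the part of this sum with $k_-\le k<k_+$. The last inequality in \eqref{C-6} implies $u_0^2\le4(X+D)$. The remaining cells have total mass at most $C(b_{k_-}+1/b_{k_+})\le C/b_{k_+}$, and their dispersion is at most $D_-+CH/b_{k_+}$. Therefore,
\[
D\le CX+CD_-+\frac C{b_{k_+}}(H+X+D).
\]
For large $k_+$, the term containing $D$ on the right can be absorbed.

It remains to bound $X$. By \eqref{C-6},
\[
X\le2W+C\sum_{k_-\le k<k_+}b_k(u_k-u_0)^2.
\]
The terms with $0<k<k_+$ add up to at most $C_*\Gamma$. For $k_-\le k<0$, we have
\[
b_k^{1/2}|u_k-u_0|\le\sum_{j=k+1}^02^{-\alpha(j-k)/2}\,b_j^{1/2}|u_j-u_{j-1}|.
\]
By Young's convolution inequality, these terms add up to at most $C\Gamma$. Thus $X\le C_*(W+\Gamma)$, with a constant independent of $R$.
\end{proof}

\subsection{An invariant set}
We now fix the constants.
\begin{enumerate}
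\item We take $k_+>k_0$ so large that Lemma \ref{L4.4} applies and that, after its insertion into \eqref{D-7}, the coefficient of $H$ is at most $-1/2$. This involves only constants of type $C$.
\item We take $L$ from Lemma \ref{L4.1}.
\item We take $n$ so large that Lemma \ref{L4.3} applies and that Lemma \ref{L4.2} gives
\begin{equation}\label{D-9}
\kappa(x)\ge\kappa_0:=1+\frac{1-q}\alpha,\qquad x\in I_k,\quad k<k_-.
\end{equation}
\end{enumerate}
For $\eta_1,\eta_2\in(0,1/2]$, we define the modified dispersion
\[
\mathcal E:=D-\eta_1V+\eta_2H.
\]
By \eqref{D-5}, it satisfies
\begin{equation}\label{D-10}
\eta_2(D+H)\le\mathcal E\le D+H.
\end{equation}

\begin{proposition}\label{P4.1}
There are $\eta_1,\eta_2$ such that, for large $R$, the set
\[
\mathcal C:=\big\{f\in\Sigma:\ m_k(f)\ge\um_k\ \ (k_-\le k\le k_+),\quad\mathcal E(f)\le h\sigma^{5/4}\big\}
\]
is convex and satisfies $P(\mathcal C)\subset\mathcal C$. Every solution with $f^{\rm in}\in\mathcal C$ satisfies \eqref{sync}.
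\end{proposition}

\begin{proof}
On the section, we have $t=1$ and $\theta=s=0$. Hence $Z,m_k,D,H$ and the quantities in \eqref{B} are linear in $f$. Each $V_k$ is concave by \eqref{D-5}, so $\mathcal E$ is convex. Thus $\mathcal C$ is convex.

Let $f^{\rm in}\in\mathcal C$. By the choice of $k_+$,
\[
\dot H\le-\tfrac12H+C_*(W+\Gamma+D_-)+C\delta.
\]
We combine this with \eqref{D-6} and \eqref{D-8} to obtain
\begin{align*}
\dot{\mathcal E}\le{}&-(c_*-C_*\eta_1-C_*\eta_2)W-(c_*\eta_1-C_*\eta_2)\Gamma\\
&-(1-C_*\eta_2)D_--\tfrac12\eta_2H+C_*\delta,
\end{align*}
with constants independent of $\eta_1,\eta_2$. We choose first $\eta_1$ and then $\eta_2$ so small that all three brackets are positive. Lemma \ref{L4.4} and \eqref{D-10} then give the Gr\"onwall inequality
\[
\dot{\mathcal E}\le-c_*\mathcal E+C_*h\sigma^{3/2}\qquad\mbox{a.e. on }[1,T].
\]
For large $R$, the right-hand side is negative whenever $\mathcal E\ge h\sigma^{5/4}$. Hence
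\[
\mathcal E(Pf^{\rm in})=\mathcal E(T)\le h\sigma^{5/4}.
\]
By \eqref{D-10}, the measure $Pf^{\rm in}$ satisfies $D+H\le h\sigma^{5/4}/\eta_2\le h\sigma$, so it lies in $\Sigma$. The lower bounds on its core masses follow from Lemma \ref{L4.1}. Thus $Pf^{\rm in}\in\mathcal C$.

Finally, \eqref{C-1} and \eqref{C-5} give \eqref{sync} up to the first return. Both $|Z|$ and $|\dot Z|$ are unchanged by the scaling symmetry, so iteration gives \eqref{sync} for all $t\ge1$.
\end{proof}

\section{Nonconvergence and existence of periodic solutions}\label{sec:5}
In this section, we show that narrow initial data reach $\mathcal C$ and that \eqref{sync} excludes a scaling limit. We then complete the proof of Theorem \ref{main}.

\subsection{Entrance into the invariant set}
\begin{lemma}\label{L5.1}
Let $f^{\rm in}\in\mathcal M$ be supported in $[1-e^{-R},1+e^{-R}]$, with $\operatorname{Im}Z(f^{\rm in})=0$. Set $N:=k_+-k_-+1$. Then $P^if^{\rm in}\in\Sigma$ for $0\le i\le N$, and $P^Nf^{\rm in}\in\mathcal C$.
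\end{lemma}

\begin{proof}
Since $A_j\ge2^\alpha$, the datum satisfies \eqref{B}. The solution vanishes on $(0,1/2)$. For $x\ge R/2$, we have $2^\alpha ht\,a(x)\ge1$, and therefore
\[
\int_{x\ge R/2}(1+a)\,dg_t\le(2^\alpha ht)^j\big(A_j^j+A_{j+1}^{j+1}\big),\qquad j\ge1.
\]
Fix an integer $j\ge C_1+1$, with $C_1$ as in Lemma \ref{L3.2}. The function $Y=D[0]+H[0]$ satisfies $Y(1)\le C\varepsilon$ and
\[
\dot Y\le C_1Y+Ch\sigma^2(ht)^j+C\varepsilon.
\]
Integration yields
\[
Y(t)\le Ch\sigma^2(ht)^j+C\varepsilon t^{C_1}.
\]
Now let $1\le t\le2^{\alpha(N+1)}$. Then $t\le C_*/h$. Since $\varepsilon$ is exponentially small in $R$, we obtain $Y\le C_*h\sigma^2$ on this interval.

We have $|Z-1|\le C\sqrt Y$, so the mean phase satisfies $|\theta|\le C\sqrt Y<1$. By \eqref{C-3} and Lemma \ref{L3.2},
\[
D+H\le C_*h\sigma^2\le h\sigma^{5/4},\qquad|\dot\theta|\le Ch.
\]
Thus the clock is strictly increasing, and it takes the values $i=0,\dots,N$ at times $t_i$ in this interval. By the scaling symmetry, $P^if^{\rm in}=S_{t_i^{1/\alpha}}f_{t_i}$, and these measures belong to $\Sigma$.

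By Lemma \ref{L4.1} and induction, $m_k(P^if^{\rm in})\ge\um_k$ for $k_+-i<k\le k_+$. For $i=N$, this covers all $k_-\le k\le k_+$. The bound on $\mathcal E$ follows from \eqref{D-10}.
\end{proof}

\subsection{Synchronization excludes a scaling limit}
\begin{lemma}\label{L5.2}
For large $R$, no solution satisfying \eqref{B} and \eqref{sync} can satisfy \eqref{A-2}.
\end{lemma}

\begin{proof}
Suppose that \eqref{A-2} holds with $F\ne0$. By \eqref{B}, the variable $\log(x/t^{1/\alpha})$ has exponential tails under $g_t$, uniformly in $t$. If $\ell(t)/t^{1/\alpha}$ tended to $0$ or $\infty$ along a sequence $t\to\infty$, the limit $F$ would vanish. Hence this ratio is eventually bounded above and below. Consequently, the law of $\log_2(x/\ell(t))$ under $g_t$ converges weakly to a probability measure, and its mean converges as well.

Define the continuous function
\[
\beta(t):=\int\log_2x\,g_t(dx)=\alpha^{-1}\log_2t+O(1).
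\]
We have just shown that $\beta(t)-\log_2\ell(t)$ and $Z(f_t)e^{-2\pi\mathrm i\log_2\ell(t)}$ converge. Hence $|Z(f_t)|e^{2\pi\mathrm i(\theta(t)-\beta(t))}$ converges, and its limit is nonzero by \eqref{sync}. Since $\theta-\beta$ is continuous, it has a finite limit.

On the other hand, \eqref{sync} gives $|\theta(t)-\theta(1)|\le Ch\log t$. For small $h$, this forces $\theta-\beta\to-\infty$, which is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
\noindent$\bullet$ Step A (The first assertion): Let $f^{\rm in}$ be supported in $[1,1+e^{-R}]$. By the intermediate value theorem, there is $\ell_0$ in this interval with $\operatorname{Im}Z(S_{\ell_0}f^{\rm in})=0$. Lemma \ref{L5.1} applies to the solution
\[
\tilde f_t:=S_{\ell_0}f_{1+\ell_0^\alpha(t-1)}.
\]
It satisfies \eqref{sync} during the first $N$ returns by Lemma \ref{L3.3} and \eqref{C-1}, and afterwards by Proposition \ref{P4.1}. By Lemma \ref{L5.2}, it violates \eqref{A-2}. Both conclusions carry over to $f_t$, with a larger constant in \eqref{sync}.

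\medskip
\noindent$\bullet$ Step B (A compact convex invariant set): Since $q\le0$, we have
\[
(x+y)^q-x^q-y^q\le-\max\{x^q,y^q\}.
\]
Let $f^{\rm in}\in\mathcal C$ and $t\in[1,T]$. The cells with $k\ge k_-$ lie in $[2^{k_--1},\infty)$, so they contribute at most $B_R:=2^{(k_--1)(q-1)}$ to $M_q$. By \eqref{D-9},
\[
\dot M_q\le-\langle f_t,\kappa x^q\rangle\le-\kappa_0(M_q-B_R).
\]
We integrate this and use $M_q(S_\ell f)=\ell^{1-q}M_q(f)$ and $2^{\alpha/2}\le T\le4^\alpha$ to find
\[
M_q(Pf^{\rm in})\le2^{-\alpha/2}M_q(f^{\rm in})+4^{1-q}B_R.
\]
The set $\mathcal C$ contains $P^N\delta_1$ by Lemma \ref{L5.1}. Thus, for a sufficiently large $\bar M$ depending on $R$, the set
\[
\mathcal C_0:=\{f\in\mathcal C:\ M_q(f)\le\bar M\}
\]
is nonempty, convex and invariant under $P$.

We equip $\mathcal C_0$ with the topology of weak convergence of the mass distributions $g=xf$. These are tight on $(0,\infty)$ by \eqref{B}. The first condition in \eqref{B} is equivalent to the same condition for open intervals, so it is closed. The moment conditions are closed by lower semicontinuity. The functionals $Z,m_k,V_k,D$ are continuous, and $H$ is continuous by uniform integrability. Hence $\mathcal C_0$ is compact.

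\medskip
\noindent$\bullet$ Step C (Continuity of $P$): Let $f^i\to f$ in $\mathcal C_0$. The corresponding solutions satisfy \eqref{B} and $M_q\le\bar M$ on $[1,4^\alpha]$. For $\varphi\in C_c^1(0,\infty)$, we have $|\Delta\varphi|\le C_\varphi\min\{x,y\}$, and $\Delta\varphi=0$ when $x+y$ is small. Therefore $K\Delta\varphi/(xy)$ is bounded and continuous on $(0,\infty)^2$.

By tightness and the Arzel\`a--Ascoli theorem, every subsequence of $(g^i_t)$ has a further subsequence which converges weakly, uniformly in $t$. The limit inherits the moment bounds, and we can pass to the limit in \eqref{A-1}. By uniqueness, the limit is the mass distribution of the solution with datum $f$.

It follows that the order parameters, the mean phases and the clocks converge uniformly. Since $\dot s\ge c$, the return times converge too. Hence $Pf^i\to Pf$.

\medskip
\noindent$\bullet$ Step D (The second assertion): By the Schauder--Tychonoff theorem, $P$ has a fixed point in $\mathcal C_0$. Let $f^*_t$ be the corresponding solution, let $T$ be its return time, and set $\lambda:=T^{1/\alpha}$. Then $|\lambda-2|\le Ch$ by Lemma \ref{L3.3}. The solutions $S_\lambda f^*_{\lambda^\alpha t}$ and $f^*_t$ agree at $t=1$, so they agree for all $t\ge1$. We extend $f^*$ to all $t>0$ by \eqref{per}. Proposition \ref{P4.1} gives \eqref{sync}, and Lemma \ref{L5.2} excludes \eqref{A-2}. In particular, $S_{t^{1/\alpha}}f^*_t$ is not constant. \qed

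\section{Support of the periodic solution}\label{sec:6}
In this section, we show that the periodic solution for a positive kernel is not confined to a dyadic lattice, or to any proper closed set of sizes.

\begin{corollary}
If $\chi>0$, then $\Supp f^*_t=(0,\infty)$ for all $t>0$.
\end{corollary}

\begin{proof}
For $0\le\varphi\in C^1_c(0,\infty)$ and $t$ in a compact subinterval of $(0,\infty)$, the loss rate is bounded on $\Supp\varphi$. Hence
\[
\frac d{dt}\langle f^*_t,\varphi\rangle\ge-C_\varphi\langle f^*_t,\varphi\rangle+\frac12\iint K(x,y)\varphi(x+y)f^*_t(dx)f^*_t(dy).
\]
Thus, if $x,y\in\Supp f^*_t$, then $x$, $y$ and $x+y$ belong to the support at all later times. By induction, so do all positive integer multiples of $x$.

Take $x_0\in\Supp f^*_1$. By \eqref{per}, the size $\lambda^{-j}x_0$ belongs to the support at time $\lambda^{-j\alpha}$. Hence, for any $t>0$, the support of $f^*_t$ contains all positive integer multiples of $\lambda^{-j}x_0$ for all large $j$. These points are dense in $(0,\infty)$.
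\end{proof}

\section{Conclusion}\label{sec:7}
We have shown that homogeneity, analyticity and two-sided comparability with $(x+y)^\gamma$ do not imply the scaling hypothesis, for any $\gamma<1$. In our examples, the typical size still grows like $t^{1/(1-\gamma)}$, but the logarithms of the sizes remain synchronized modulo $\log2$, and the rescaled distribution never settles. The same invariant set contains a solution which is exactly periodic in self-similar variables.

Several questions remain. We do not prove that the periodic solution is unique, or that the solution issued from monomers converges to it. Our kernels are designed for the purpose, and the result does not decide the hypothesis for specific physical kernels such as the Brownian one. Finally, the proof relies on the absorption condition $(\mathcal A_4)$. It would be interesting to treat positive kernels for which $\chi$ decreases away from the diagonal, as in \cite{H-N-V}.

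\end{document}
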